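\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}

\title[Bogomolov--Tschinkel equivalence]{Bogomolov--Tschinkel equivalence and the curves with transcendental moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
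Two hyperbolic curves are equivalent in the sense of Bogomolov and Tschinkel if each is dominated by a finite \'etale cover of the other. We solve the equivalence problem for all complex curves that cannot be defined over a number field. Equivalence is the same as commensurability, except for an explicit class of branched covers of elliptic curves, and on that class it is decided by a divisibility condition on ramification indices. The proof uses derivations of the field $\CC$, extremal quadratic differentials and Hodge theory.

The same argument extends Thurston's rigidity theorem from postcritically finite rational maps to postcritically finite correspondences on curves of any genus.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to decide when two curves with transcendental moduli lie over each other. Following Bogomolov and Tschinkel \cite{BT02,BT05}, we say that a curve $X$ \emph{lies over} a curve $Y$, and write $X\Rightarrow Y$, if some finite \'etale cover of $X$ has a nonconstant morphism to $Y$. The curves are \emph{equivalent}, written $X\Leftrightarrow Y$, if each lies over the other. They are \emph{commensurable} if they have a common finite \'etale cover. Our curves may be projective or affine, and we call a complex curve \emph{transcendental} if it cannot be defined over $\Qbar$. The full classification needs some notation and is stated in Section \ref{basic}. Its main part is the following.

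\begin{thm}\label{intro}
Let $X$ and $Y$ be equivalent hyperbolic curves over $\CC$, with $X$ transcendental. Then $X$ and $Y$ are commensurable, unless both are Latt\`es curves.
\end{thm}

A projective transcendental curve of genus at least two is a \emph{Latt\`es curve} if it, or one of its \'etale double covers, has a nonconstant map $p$ to an elliptic curve whose ramification indices satisfy
\[
e_p(x)\mid e_p(x')\quad\text{whenever}\quad p(x')=M\,p(x),
\]
for some integer $M\ge2$. The affine case is in Definition \ref{lattes}. Every Latt\`es curve is a true exception, since its equivalence class contains infinitely many commensurability classes. We also determine exactly when two Latt\`es curves are equivalent.

The exceptions are rare. The field of moduli of a Latt\`es curve has transcendence degree one, so from transcendence degree two onwards equivalence and commensurability coincide. In particular, a very general curve of genus at least three is equivalent only to its own \'etale covers.

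The situation over small fields is entirely different. Bogomolov and Tschinkel \cite{BT02} proved that over $\ov{\mathbb F}_p$, $p\ge5$, every hyperelliptic curve of genus at least two lies over every projective curve. They conjectured that all projective curves of genus at least two over $\ov{\mathbb F}_p$ have this property, and so form one equivalence class, and they asked the same question over $\Qbar$. They also showed that in characteristic zero every hyperelliptic curve of genus at least two lies over $y^2=x^6-1$. Poonen \cite{Poonen} extended this to many Galois covers of curves of genus at most two. The conjecture of \cite{BT05} that $y^2=x^6-1$ lies over every projective curve over $\Qbar$ is proved in the recent preprint \cite{Univ}. Thus all curves of genus two over $\Qbar$ are equivalent. Over $\CC$, Markovi\'c \cite{Markovic} used the constructions of \cite{BT02} to disprove the Putman--Wieland conjecture in genus two.

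These results construct correspondences. A classification also needs obstructions, and here the closest earlier work is that of Mochizuki \cite{Mochi}. He treats correspondences in which \emph{both} maps are \'etale, by means of Margulis' theorem on commensurators. A correspondence with one ramified side does not come from an isometry of the upper half plane, so that method does not apply to it. We know of no earlier determination of the equivalence class of any transcendental curve.

Our approach is to fix a derivation of the field $\CC$. Each curve then has a Kodaira--Spencer class, and we show that the Teichm\"uller norm of this class cannot increase when we pass from $X$ to a curve $Y$ with $X\Rightarrow Y$. For equivalent curves the norms agree, and this forces the correspondence to match up two flat metrics. If the curves are not commensurable, we obtain a self-correspondence which is a proper dilation of a flat surface. Hodge theory then produces an elliptic curve, and an irreducibility lemma for fiber products gives the divisibility condition.

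Several of these ideas have earlier sources. The study of an arithmetically defined class through an invariant attached to a derivation goes back to Manin and Buium (see \cite{Buium}); for orbits of commensurators it is carried out in \cite{FS,CFN}. The $L^1$ contraction of the trace on quadratic differentials, with its case of equality, is the basis of Thurston's rigidity theorem \cite{DH,Epstein}. The use of torsion points together with Abhyankar's lemma to build correspondences is taken from \cite{BT02}. The method has an inherent limit: every derivation vanishes on $\Qbar$, so we prove nothing about the questions of \cite{BT02} over $\Qbar$ or $\ov{\mathbb F}_p$.

Finally, we give an application to dynamics. Self-correspondences that are \'etale on exactly one side are the \emph{admissible} correspondences of Bartholdi, Dudko and Pilgrim \cite{BDP}, and they generalize postcritically finite rational maps. In Section \ref{pcf} we show that a postcritically finite correspondence is defined over $\Qbar$ unless it has an invariant rational function or is semiconjugate to a flexible Latt\`es map. Ingram \cite{Ingram} proved rigidity for correspondences $g(y)=h(x)$ with $g,h$ polynomials and $\deg g<\deg h$, and conjectured an extension to rational functions. He assumes only that each critical point has one finite orbit. We assume that the whole postcritical set is finite, and we allow any irreducible correspondence on any curve.

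\section{The setting and the main results}\label{basic}

\subsection{Curves and correspondences}
A \emph{curve} $X$ is a smooth connected algebraic curve over $\CC$, and $\ov X$ is its smooth completion. It has \emph{type} $(g,n)$ if $\ov X$ has genus $g$ and $\ov X\setminus X$ has $n$ points. It is \emph{hyperbolic} if $\chi(X)=2-2g-n<0$. In that case $d(X)$ denotes the transcendence degree over $\QQ$ of its field of moduli, so that $X$ is transcendental if and only if $d(X)\ge1$.

A \emph{map} is a nonconstant morphism, and we use the same letter for its extension to the completions. A \emph{cover} is a finite \'etale map. By Riemann--Hurwitz, every map $f\colon Z\to Y$ satisfies
\begin{equation}\label{RH}
-\chi(Z)\ \ge\ -\chi(Y)\deg f,\qquad\text{with equality if and only if $f$ is a cover.}
\end{equation}

A \emph{correspondence from $X$ to $Y$} is a pair $(\pi,f)$ consisting of a cover $\pi\colon Z\to X$ and a map $f\colon Z\to Y$. Let $(\pi',f')$ be a correspondence from $Y$ to $W$, with source $Z'$. Any component of $Z\times_YZ'$ is a cover of $Z$, and so it gives a correspondence $(\pi'',f'')$ from $X$ to $W$, which we call a \emph{composite}. Comparing degrees over $Y$ gives
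\begin{equation}\label{degrees}
\frac{\deg f''}{\deg\pi''}=\frac{\deg f}{\deg\pi}\cdot\frac{\deg f'}{\deg\pi'}.
\end{equation}

A correspondence $(\pi,f)$ from a hyperbolic curve $X$ to itself is \emph{contracting} if $f$ is not a cover. By \eqref{RH} this means $\deg f<\deg\pi$. Taking degrees, we see that for a contracting correspondence
\begin{equation}\label{noinv}
u\in\CC(X),\quad u\circ f=u\circ\pi\quad\Longrightarrow\quad u\text{ is constant.}
\end{equation}

We use two known facts about commensurability.

\begin{fact}[{\cite[Theorems A and B]{Mochi}}]\label{mochi}
A hyperbolic curve is commensurable with only finitely many curves of each type. If $X$ is a general projective curve of genus at least three, then every curve commensurable with $X$ is a cover of $X$.
\end{fact}

\begin{fact}[{\cite{Margulis}; see also \cite{Mochi}}]\label{margulis}
Let $X=\Gamma\backslash\HH$ be a hyperbolic curve. Either $\Gamma$ has finite index in its commensurator in $PSL_2(\RR)$, or $\Gamma$ is arithmetic. In the second case $X$ can be defined over $\Qbar$.
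\end{fact}

\subsection{Ramification and torsion orbicurves}
We order $\{1,2,\ldots\}\cup\{\infty\}$ by divisibility, with the convention that everything divides $\infty$ and that $\infty$ divides only itself. Given a curve $X$ and a map $p\colon\ov X\to C$, put
\[
\eps_p(x)=\begin{cases}e_p(x)&\text{if }x\in X,\\ \infty&\text{if }x\in\ov X\setminus X,\end{cases}
\]
where $e_p$ is the ramification index.

\begin{lem}[Abhyankar]\label{abh}
Let $p\colon\ov X\to C$ and $p'\colon\ov Y\to C$ be maps such that $\eps_{p'}(y)\mid\eps_p(x)$ whenever $p(x)=p'(y)$. Then there is a correspondence $(\pi,f)$ from $X$ to $Y$ with $p\circ\pi=p'\circ f$. If $\eps_{p'}(y)=\eps_p(x)$ for all such pairs, then $X$ and $Y$ are commensurable.
\end{lem}

\begin{proof}
Let $\ov Z$ be the normalization of a component of $\ov X\times_C\ov Y$, with projections $\pi$ and $f$, and let $Z=\pi^{-1}(X)$. For $z\in Z$, the number $e=\eps_p(\pi(z))$ is finite, and hence so is $e'=\eps_{p'}(f(z))$. Thus $f(z)\in Y$, and $e_\pi(z)=\operatorname{lcm}(e,e')/e=1$. The last statement follows by symmetry.
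\end{proof}

We will need a partial converse. If $p$ maps to an elliptic curve $\CC/\Lambda$, we write $\omega_p=p^*dz$, so that $e_p(x)=\operatorname{ord}_x\omega_p+1$.

\begin{lem}\label{divide}
Let $(\pi,f)$ be a correspondence from $X$ to $Y$, with source $Z$. Let $p$ and $p'$ be maps from $\ov X$ and $\ov Y$ to elliptic curves, and suppose that $\pi^*\omega_p$ is a constant multiple of $f^*\omega_{p'}$. Then $\eps_{p'}(f(z))\mid\eps_p(\pi(z))$ for all $z\in\ov Z$.
\end{lem}

\begin{proof}
If $z\notin Z$ then $\pi(z)\notin X$, because $\pi$ is finite, and there is nothing to prove. If $z\in Z$, comparing orders of vanishing gives $e_p(\pi(z))=e_f(z)\,e_{p'}(f(z))$.
\end{proof}

\begin{defn}
A \emph{torsion orbicurve} is a pair $(E,m)$, where $E$ is an elliptic curve and $m\colon E\to\{1,2,\ldots\}\cup\{\infty\}$ is a function whose \emph{support} $\{m\ne1\}$ is a nonempty finite set of torsion points. A \emph{model} of $(E,m)$ is a curve $X$ with a map $p\colon\ov X\to E$ such that $\eps_p=m\circ p$.
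\end{defn}

The orbifold $(E,m)$ is uniformized by a Fuchsian group of finite covolume. Such a group has a torsion-free normal subgroup of finite index \cite{Fox}, so there are models for which $p$ is Galois. All models are hyperbolic, and any two are commensurable by Lemma \ref{abh}. We may therefore use the symbols $\Rightarrow$ and $\Leftrightarrow$ for torsion orbicurves, meaning the corresponding relations for their models.

\begin{defn}\label{order}
Let $E=\CC/\Lambda$ and $E'=\CC/\Lambda'$, and regard $m$ and $m'$ as periodic functions on $\CC$. We write $(E,m)\succeq(E',m')$ if there are $\lambda\in\CC^*$ and $b\in\CC$ such that the lattices $\lambda\Lambda'$ and $\Lambda$ are commensurable and
\[
m'(z)\mid m(\lambda z+b)\qquad\text{for all }z\in\CC.
\]
\end{defn}

\subsection{Latt\`es curves and the classification}

\begin{defn}\label{lattes}
A transcendental hyperbolic curve $X$ is a \emph{Latt\`es curve} if there are a cover $X'\to X$ of degree at most two, a map $p\colon\ov{X'}\to E$ to an elliptic curve, and an integer $M\ge2$ such that
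\begin{equation}\tag{$*$}\label{star}
\eps_p(x)\mid\eps_p(x')\quad\text{for all $x,x'\in\ov{X'}$ with }p(x')=M\,p(x).
\end{equation}
Given such data, put $m(u)=\gcd\{\eps_p(x):p(x)=u\}$. We call $(E,m)$ an \emph{orbicurve of $X$}.
\end{defn}

Lemma \ref{easy} will show that $(E,m)$ is a torsion orbicurve. We can now state our results in full. The first one characterizes the exceptions.

\begin{thm}\label{char}
For a transcendental hyperbolic curve $X$, the following are equivalent.
\begin{enumerate}
\item $X$ is equivalent to a curve that is not commensurable with $X$.
\item $X$ has a contracting correspondence.
\item $X$ is a Latt\`es curve.
\item $X$ is equivalent to a torsion orbicurve.
\item $X$ is equivalent to infinitely many nonisomorphic curves of one type.
\end{enumerate}
These conditions imply that $d(X)=1$.
\end{thm}

The second solves the equivalence problem, and it contains Theorem \ref{intro}.

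\begin{thm}\label{main}
Let $X$ and $Y$ be hyperbolic curves, with $X$ transcendental. Then $X\Leftrightarrow Y$ if and only if at least one of the following holds.
\begin{enumerate}
\item $X$ and $Y$ are commensurable.
\item $X$ and $Y$ are Latt\`es curves, and for one (equivalently, every) choice of orbicurves $(E,m)$ of $X$ and $(E',m')$ of $Y$ we have
\[
(E,m)\succeq(E',m')\quad\text{and}\quad(E',m')\succeq(E,m).
\]
\end{enumerate}
\end{thm}

Both theorems are proved in Section \ref{proofs}. Together with Fact \ref{mochi} they give the following.

\begin{cor}
Let $X$ be a hyperbolic curve with $d(X)\ge2$. Then every curve equivalent to $X$ is commensurable with $X$, and there are finitely many such curves of each type. If $X$ is a very general projective curve of genus at least three, then they are exactly the covers of $X$.
\end{cor}

\section{A Schwarz lemma for Kodaira--Spencer classes}

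Throughout this section $\delta$ is a derivation of the field $\CC$.

\subsection{The Kodaira--Spencer functional}
For a projective curve $C$, let $Q^1(C)$ be the space of rational quadratic differentials on $C$ with at most simple poles. These are exactly the rational quadratic differentials for which $\|q\|=\int_C|q|$ is finite. A map $h\colon C'\to C$ induces a pullback $h^*$ and a trace $h_*$ between these spaces, and
\[
\|h^*q\|=\deg h\,\|q\|,\qquad\|h_*q'\|\le\|q'\|,\qquad h_*h^*q=(\deg h)\,q.
\]
For any curve $X$, let $Q(X)\subset Q^1(\ov X)$ be the finite-dimensional subspace of differentials that are holomorphic on $X$. A map $Z\to Y$ pulls $Q(Y)$ back into $Q(Z)$. The trace along a \emph{cover} $Z\to X$ sends $Q(Z)$ into $Q(X)$.

For nonconstant $t\in\CC(C)$, let $D_t$ be the unique derivation of $\CC(C)$ that extends $\delta$ and kills $t$. If $D$ is any extension of $\delta$, then $D-D_t=D(t)\,\partial/\partial t$ is a rational vector field. Its product with a quadratic differential is a rational $1$-form.

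\begin{lem}\label{local}
If the nonzero functions $s,t\in\CC(C)$ vanish at $x$, then the vector field $D_t-D_s$ vanishes at $x$.
\end{lem}

\begin{proof}
We may assume that $t$ is a uniformizer at $x$. Then $t\colon C\to\PP^1$ is \'etale at $x$, so $D_t$ preserves the local ring $\mathcal O_x$. Write $s=ut^e$ with $u\in\mathcal O_x^*$ and $e\ge1$. Then
\[
D_t-D_s=D_t(s)\frac{\partial}{\partial s}=\frac{D_t(u)}{u}\,s\frac{\partial}{\partial s}.
\]
The field $s\,\partial/\partial s$ vanishes at $x$, because $ds/s$ has a simple pole there.
\end{proof}

Choose an extension $D$ of $\delta$ to $\CC(C)$, and for each $x\in C$ a nonzero function $t_x$ vanishing at $x$. For $q\in Q^1(C)$ put
\begin{equation}\label{kappa}
\kappa(q)=\sum_{x\in C}\Res_x\big((D-D_{t_x})\,q\big)=\sum_{x\in C}\Res_x\Big(D(t_x)\frac{q}{dt_x}\Big).
\end{equation}
By Lemma \ref{local}, each term is independent of $t_x$. Almost all terms vanish, since $D$ preserves $\mathcal O_x$ for almost all $x$. By the residue theorem, the sum is independent of $D$.

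\begin{lem}\label{trace}
Let $h\colon C'\to C$ be a map of projective curves. Then $\kappa(h_*q')=\kappa(q')$ for all $q'\in Q^1(C')$. In particular $\kappa(h^*q)=(\deg h)\,\kappa(q)$ for all $q\in Q^1(C)$.
\end{lem}

\begin{proof}
Compute $\kappa(q')$ with the unique extension of $D$ to $\CC(C')$, and use the function $t_x\circ h$ at every point above $x$. The sum of the residues of $D(t_x)\,q'/dt_x$ at these points is the residue at $x$ of its trace, and this trace is $D(t_x)\,h_*q'/dt_x$.
\end{proof}

For a hyperbolic curve $X$, let $\kappa_X\in Q(X)^*$ be the restriction of $\kappa$. This is a classical object. Put $S=\ov X\setminus X$ and take the $t_x$ to be uniformizers. The family $(D-D_{t_x})_x$ represents the Kodaira--Spencer class in $H^1(\ov X,T_{\ov X}(-S))$, which is the obstruction to extending $\delta$ to a derivation of $\mathcal O_{\ov X}$ preserving the ideal of $S$. Up to sign, \eqref{kappa} is its Serre pairing with $q$.

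\begin{fact}\label{KS}
As $\delta$ runs over the derivations of $\CC$, the functionals $\kappa_X$ span a subspace of $Q(X)^*$ of dimension $d(X)$.
\end{fact}

We recall the reason. Let $\mathcal M$ be a fine moduli scheme over $\Qbar$ of pointed curves with level structure, and let $\xi\in\mathcal M(\CC)$ represent $X$. The rule $\varphi\mapsto\delta(\varphi(\xi))$, for local functions $\varphi$ defined over $\Qbar$, gives a tangent vector at $\xi$. As $\delta$ varies, these vectors span a space of dimension $\operatorname{tr.deg}\Qbar(\xi)=d(X)$. The Kodaira--Spencer map of the universal family is an isomorphism \cite[Chapter XI]{ACG}, and it sends this vector to the class above.

\begin{exmp}
For $X=\PP^1\setminus\{0,1,\infty,t\}$, the space $Q(X)$ is spanned by $q=dz^2/\big(z(z-1)(z-t)\big)$. Taking $D=D_z$ gives $\kappa_X(q)=-\delta(t)/\big(t(t-1)\big)$.
\end{exmp}

\subsection{The inequality and its case of equality}

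\begin{lem}\label{T}
Let $(\pi,f)$ be a correspondence between hyperbolic curves, from $X$ to $Y$, and put
\[
T=\frac1{\deg f}\,\pi_*f^*\colon Q(Y)\longrightarrow Q(X).
\]
Then $\kappa_X\circ T=\kappa_Y$ and $\|Tq\|\le\|q\|$. If $\|Tq\|=\|q\|$, then
\[
f^*q=\frac{\deg f}{\deg\pi}\,\pi^*(Tq).
\]
\end{lem}

\begin{proof}
The identity follows from Lemma \ref{trace}, and the inequality from the norm relations above. Suppose that $\|Tq\|=\|q\|\ne0$. On a small disc in $X$ we have $\pi_*f^*q=\sum q_i$, where the $q_i$ come from the sheets of $\pi$. Equality of the norms forces $|\sum q_i|=\sum|q_i|$ at every point. Hence the rational function $f^*q/\pi^*(Tq)$ takes only nonnegative real values on a nonempty open set, and so it is a nonnegative constant. Taking norms shows that the constant is $\deg f/\deg\pi$.
\end{proof}

Let $\|\kappa_X\|$ be the dual norm of $\kappa_X$, that is, the Teichm\"uller norm of the Kodaira--Spencer class. If $\kappa_X\ne0$, there is a unique $q_X\in Q(X)$ with
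\[
\|q_X\|=1,\qquad\kappa_X(q_X)=\|\kappa_X\|.
\]
It exists by compactness. If $q_1$ and $q_2$ both have these properties, then $\|q_1+q_2\|=2$. As in the last proof, $q_1/q_2$ is then a positive constant, so $q_1=q_2$.

\begin{thm}\label{schwarz}
Let $(\pi,f)$ be a correspondence between hyperbolic curves, from $X$ to $Y$. Then $\|\kappa_Y\|\le\|\kappa_X\|$. If $\|\kappa_Y\|=\|\kappa_X\|\ne0$, then
\[
f^*q_Y=\frac{\deg f}{\deg\pi}\,\pi^*q_X.
\]
\end{thm}

\begin{proof}
We may assume that $\kappa_Y\neq0$. By Lemma \ref{T},
\[
\|\kappa_Y\|=\kappa_X(Tq_Y)\le\|\kappa_X\|\,\|Tq_Y\|\le\|\kappa_X\|.
\]
If equality holds, then $\|Tq_Y\|=1$ and $Tq_Y=q_X$. The last part of Lemma \ref{T} gives the formula.
\end{proof}

In particular, by Fact \ref{KS}, a curve that lies over a transcendental hyperbolic curve is itself transcendental.

\begin{cor}\label{line}
Let $(\pi,f)$ be a contracting correspondence on a transcendental hyperbolic curve $X$, and let $c=\deg f/\deg\pi$. Then
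\[
V=\{q\in Q(X):f^*q=c\,\pi^*q\}
\]
has dimension one, and it contains $q_X$ for every $\delta$ with $\kappa_X\ne0$. Moreover $d(X)=1$.
\end{cor}

\begin{proof}
By Lemma \ref{T} and the relation $\pi_*\pi^*=\deg\pi$, we have $V=\ker(T-1)$. The ratio of two nonzero elements of $V$ is constant by \eqref{noinv}, so $\dim V\le1$. The operator $T$ does not depend on $\delta$, and its transpose fixes $\kappa_X$ for every $\delta$. Fact \ref{KS} therefore gives $1\le d(X)\le\dim V$. Finally, $q_X\in V$ by Theorem \ref{schwarz}.
\end{proof}

\section{Contracting correspondences and elliptic curves}

\subsection{The elliptic quotient}

\begin{thm}\label{quotient}
Let $(\pi,f)$ be a contracting correspondence, with source $Z$, on a transcendental hyperbolic curve $X$. Let $q$ span the line of Corollary \ref{line}. Then $q$ has even order at every point of $X$, so adjoining a square root $\omega$ of $q$ defines a cover $X'\to X$ of degree at most two. Furthermore, there exist
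\begin{itemize}
\item a cover $Z'\to Z$ and lifts $\pi',f'\colon Z'\to X'$ of $\pi,f$ that form a contracting correspondence,
\item an elliptic curve $E$ and a map $p\colon\ov{X'}\to E$, surjective on fundamental groups, with $\omega_p=\omega$,
\item an integer $N$ with $|N|\ge2$,
\end{itemize}
such that $p\circ\pi'=[N]\circ p\circ f'$.
\end{thm}

\begin{proof}
\emph{Step 1: the square root.} For $z\in Z$, the relation $f^*q=c\,\pi^*q$ gives
\[
\operatorname{ord}_{\pi(z)}q+2=e_f(z)\big(\operatorname{ord}_{f(z)}q+2\big).
\]
Let $O\subset X$ be the finite set of points where $q$ has odd order. Then $\pi^{-1}(O)\subset f^{-1}(O)$, so $|O|\deg\pi\le|O|\deg f$. Since $\deg f<\deg\pi$, the set $O$ is empty. This gives the cover $X'$. The form $\omega$ is square integrable, so it is holomorphic on $\ov{X'}$.

Let $Z'$ be a component of the fiber product of $\pi$ with $X'\to X$, and let $\pi'\colon Z'\to X'$ be the projection, which is a cover. The pullback of $f^*q$ to $Z'$ is the square of $\sqrt c\,\pi'^*\omega$. Hence $f$ lifts to a map $f'\colon Z'\to X'$, and
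\[
\pi'^*\omega=\lambda\,f'^*\omega,\qquad\lambda=\pm c^{-1/2}\in\RR,\quad|\lambda|>1.
\]
Integrating $|\omega|^2$ gives $\deg\pi'=\lambda^2\deg f'$, so $(\pi',f')$ is contracting. For the rest of the proof we drop the primes.

\smallskip
\emph{Step 2: the periods of $\omega$ form a lattice, and $\lambda\in\QQ$.} The operator $R=\pi_*f^*$ acts on $H^1(\ov X,\ZZ)$ and preserves the Hodge decomposition. We have $R\omega=\mu\omega$, where
\[
\mu=\frac{\deg\pi}{\lambda}\in\RR,\qquad\mu^2=\deg\pi\,\deg f\in\ZZ.
\]
Let $\alpha\neq0$ be a holomorphic $1$-form with $R\alpha=\pm\mu\alpha$. For the Hermitian product $(\alpha,\beta)=i\int\alpha\wedge\ov\beta$ we have
\[
(f^*\alpha,\pi^*\alpha)=(R\alpha,\alpha)=\pm\mu\,(\alpha,\alpha),\qquad(f^*\alpha,f^*\alpha)(\pi^*\alpha,\pi^*\alpha)=\mu^2(\alpha,\alpha)^2.
\]
This is the case of equality in the Cauchy--Schwarz inequality. So $f^*\alpha$ is a multiple of $\pi^*\alpha$, and applying $\pi_*$ shows that $\pi^*\alpha=\pm\lambda f^*\alpha$. By \eqref{noinv} the function $(\alpha/\omega)^2$ is constant, and therefore $\alpha\in\CC\omega$.

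As $R$ and $\mu$ are real, it follows that the $\mu$-eigenspace of $R$ in $H^1(\ov X,\CC)$ is $\CC\omega\oplus\CC\ov\omega$, and that $-\mu$ is not an eigenvalue. If $\mu$ were irrational, its Galois conjugate $-\mu$ would be an eigenvalue. Hence $\mu$ and $\lambda$ are rational, and $\CC\omega\oplus\CC\ov\omega$ has a basis $v_1,v_2$ of integral classes.

Write $\omega=a_1v_1+a_2v_2$. The numbers $a_1,a_2$ are independent over $\RR$, because $\omega,\ov\omega$ are independent over $\CC$. The group $\Lambda$ of periods of $\omega$ has finite index in $\ZZ a_1+\ZZ a_2$, so it is a lattice. Put $E=\CC/\Lambda$ and $p=\int\omega$. By the choice of $\Lambda$, the map $p$ is surjective on fundamental groups.

\smallskip
\emph{Step 3: $\lambda$ is an integer.} Let $\Sigma=\{x\in\ov X:\eps_p(x)\ne1\}$ and $B=p(\Sigma)$. These sets are finite, and they are nonempty because $X$ is hyperbolic. Let $(\pi_n,f_n)$ be an $n$-fold composite of $(\pi,f)$, with source $Z_n$. Then $\pi_n^*\omega=\lambda^nf_n^*\omega$. Write $\lambda^n=a/b$ in lowest terms. The morphism $[b]p\pi_n-[a]pf_n\colon\ov{Z_n}\to E$ has zero differential, so it is a constant $w$.

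Consider $C=\{(u,v)\in E^2:bv-au=w\}$. Since $a$ and $b$ are coprime, $C$ is a translate of the image of $z\mapsto(bz,az)$. Thus $C$ is connected, and its first projection is a cover of $E$ of degree $b^2$. Since $p$ is surjective on fundamental groups, the pullback
\[
C'=\{(x,v)\in\ov X\times E:bv-a\,p(x)=w\}
\]
is a connected cover of $\ov X$. The map $(f_n,p\pi_n)\colon\ov{Z_n}\to C'$ is therefore surjective.

Fix $x\in\Sigma$. Each of the $b^2$ points $(x,v)\in C'$ is the image of some $z\in\ov{Z_n}$. Lemma \ref{divide} gives $\pi_n(z)\in\Sigma$, so $v\in B$. Hence $b^2\le|B|$. The denominators of the powers of $\lambda$ are thus bounded, and $\lambda$ is an integer $N$.

We now have $p\pi=[N]pf+w$ for some $w\in E$. Replacing $p$ by $p+s$, where $(N-1)s=w$, removes the constant.
\end{proof}

\subsection{An irreducibility lemma}
Lemma \ref{divide} gives the divisibility in \eqref{star} only for those pairs $(x,x')$ that are joined by the correspondence. We now show that a high iterate joins all of them. The passage to a Galois closure in the proof follows Fried's treatment of reducible fiber products \cite{Fried}.

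\begin{lem}\label{irred}
Let $p\colon C\to E$ be a map of degree $k$ from a projective curve to an elliptic curve. Suppose that $p$ is surjective on fundamental groups and is unramified outside a finite set $B\subset E$. If $M$ is a positive integer with $M^2>2^k|B|$, then
\[
\Gamma_M=\{(x,x')\in C^2:p(x')=M\,p(x)\}
\]
is irreducible.
\end{lem}

\begin{proof}
Write $E=\CC/\Lambda$, and let $C_M=\{(u,x')\in E\times C:Mu=p(x')\}$. This is a connected cover of $C$, with fundamental group $p_*^{-1}(M\Lambda)$. The first projection $p_M\colon C_M\to E$ has degree $k$. On fundamental groups it induces $M^{-1}p_*$, which is again surjective. The group $E[M]$ acts on $C_M$ by translating $u$.

The curve $\Gamma_M$ is the fiber product of $p$ and $p_M$. It is finite and flat over $E$, so each of its components dominates $E$. Put $K=\CC(E)$, and regard $L=\CC(C_M)$ as an extension of $K$ through $p_M$. Let $\widehat K$ be the Galois closure of the extension of $K$ given by $p$, taken inside an algebraic closure of $L$. If $L\cap\widehat K=K$, then $L$ and $\widehat K$ are linearly disjoint over $K$, and $\Gamma_M$ is irreducible.

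Suppose instead that $W=L\cap\widehat K$ is larger than $K$, and let $B_W\subset E$ be its branch locus. We have $B_W\subset B$, because $W\subset\widehat K$. We have $B_W\ne\emptyset$, because $W\subset L$ and $p_M$ is surjective on fundamental groups.

The group $E[M]$ permutes the intermediate fields of $L/K$. There are at most $2^k$ of these, since each is determined by the set of $K$-embeddings of $L$ into its algebraic closure that fix it pointwise. The stabilizer of $W$ acts freely on $B_W$ by translations, so it has at most $|B|$ elements. Hence $M^2\le2^k|B|$, contrary to the hypothesis.
\end{proof}

\begin{cor}\label{islattes}
In Theorem \ref{quotient}, the map $p$ satisfies \eqref{star} with $M=N^n$, for every large even $n$. In particular $X$ is a Latt\`es curve.
\end{cor}

\begin{proof}
An $n$-fold composite $(\pi_n,f_n)$ of $(\pi',f')$ satisfies $p\pi_n=[M]pf_n$. So $(f_n,\pi_n)$ maps $\ov{Z_n}$ nonconstantly into $\Gamma_M$. For large $n$ this map is onto by Lemma \ref{irred}. Now \eqref{star} follows from Lemma \ref{divide}.
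\end{proof}

\section{Equivalence classes and the proofs of the main theorems}\label{proofs}

\subsection{The characterization of Latt\`es curves}

\begin{lem}\label{easy}
Let $X$ be a hyperbolic curve, let $p\colon\ov X\to E$ satisfy \eqref{star} for some $M\ge2$, and define $m$ as in Definition \ref{lattes}.
\begin{enumerate}
\item The set $B=p(\{\eps_p\ne1\})$ consists of torsion points.
\item $(E,m)$ is a torsion orbicurve, and $X\Leftrightarrow(E,m)$.
\item $X$ has a contracting correspondence $(\pi,f)$ with $p\pi=[M]pf$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{star}, multiplication by $M$ sends the finite set $B$ into itself. This proves (1).

The support of $m$ lies in $B$. The definition of $m$ and condition \eqref{star} give
\[
m(p(x))\mid\eps_p(x)\mid m(M\,p(x))\qquad\text{for all }x\in\ov X.
\]
Since $X$ is hyperbolic, $\eps_p$ is not identically $1$, and so neither is $m$. Let $(Y,p')$ be a model of $(E,m)$. Lemma \ref{abh} applied to $p$ and $p'$ gives $X\Rightarrow Y$. Applied to $p'$ and $[M]p$ it gives $Y\Rightarrow X$, because $\eps_{[M]p}=\eps_p$. This proves (2).

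For (3), apply Lemma \ref{abh} to $p$ and $[M]p$. The resulting correspondence has $\deg\pi=M^2\deg f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{char}]
\emph{(1) implies (2).} Let $Y$ be equivalent to $X$ but not commensurable with it. It is hyperbolic by \eqref{RH}. Take correspondences $(\pi,f)$ from $X$ to $Y$ and $(\pi',f')$ from $Y$ to $X$. The map $f$ is not a cover, so \eqref{RH} gives
\[
\frac{\deg f}{\deg\pi}<\frac{\chi(X)}{\chi(Y)},\qquad\frac{\deg f'}{\deg\pi'}\le\frac{\chi(Y)}{\chi(X)}.
\]
By \eqref{degrees}, any composite is contracting.

\emph{(2) implies (3)} by Corollary \ref{islattes}, and \emph{(3) implies (4)} by Lemma \ref{easy} applied to $X'$.

\emph{(4) implies (5).} Let $X\Leftrightarrow(E,m)$. After translating by a torsion point we may assume that $m(0)\ne1$. Let $M_0\ge1$ annihilate the support of $m$. For each integer $\ell>M_0$ with $\ell\equiv1\pmod{M_0}$, choose a point $u_\ell$ of order $\ell$; it lies outside the support. Define $m_\ell$ by $m_\ell(u_\ell)=m(0)$ and $m_\ell=m$ elsewhere. Then
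\[
m(u)\mid m_\ell(u)\mid m(\ell u)\qquad\text{for all }u\in E,
\]
and so $(E,m_\ell)\Leftrightarrow(E,m)$ by Lemma \ref{abh}.

The orbifolds $(E,m_\ell)$ are all homeomorphic, so they have Galois models $Y_\ell$ of a single type. A hyperbolic curve has a finite automorphism group, so it is a Galois model of only finitely many orbifolds up to isomorphism. But the $(E,m_\ell)$ fall into infinitely many isomorphism classes. Indeed, the order of the finite group generated by the differences of points of the support is an invariant, and for $m_\ell$ it is divisible by $\ell$. Hence the $Y_\ell$ fall into infinitely many isomorphism classes.

\emph{(5) implies (1)} by Fact \ref{mochi}. Finally, (2) gives $d(X)=1$ by Corollary \ref{line}.
\end{proof}

\subsection{Relations between torsion orbicurves}

\begin{thm}\label{compare}
Let $(E,m)$ and $(E',m')$ be torsion orbicurves, and suppose that $j(E)$ is transcendental.
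\begin{enumerate}
\item $(E,m)\succeq(E',m')$ if and only if $E$ and $E'$ are isogenous and $(E,m)\Rightarrow(E',m')$.
\item $(E,m)\Leftrightarrow(E',m')$ if and only if $(E,m)\succeq(E',m')$ and $(E',m')\succeq(E,m)$.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose first that $(E,m)\succeq(E',m')$, with $\lambda$ and $b$ as in Definition \ref{order}. Put $\Lambda_0=\Lambda'\cap\lambda^{-1}\Lambda$ and $E_0=\CC/\Lambda_0$. The maps $z\mapsto z$ and $z\mapsto\lambda z+b$ induce covers $\alpha\colon E_0\to E'$ and $\beta\colon E_0\to E$, so $E$ and $E'$ are isogenous. Choose curves $X$ and $Y$ with maps $r\colon\ov X\to E_0$ and $r'\colon\ov Y\to E_0$ such that $\eps_r=m\circ\beta\circ r$ and $\eps_{r'}=m'\circ\alpha\circ r'$. They are models of $(E,m)$ and $(E',m')$, and $X\Rightarrow Y$ by Lemma \ref{abh}. This argument does not use the hypothesis on $j(E)$. It proves the ``only if'' part of (1) and the ``if'' part of (2).

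For the other implications, let $(X,p)$ and $(Y,p')$ be models of the two orbicurves. We first show that for every derivation $\delta$,
\begin{equation}\label{norm}
\|\kappa_X\|=\nu(E):=\frac{|\kappa(dz^2)|}{\|dz^2\|},\qquad\text{and}\qquad q_X\in\CC\,\omega_p^2\ \text{ if }\kappa_X\ne0.
\end{equation}
By Lemma \ref{trace}, $\nu(E)=|\kappa(\omega_p^2)|/\|\omega_p^2\|$. This settles the case $\kappa_X=0$, and it reduces the first assertion to the second. Suppose that $\kappa_X\ne0$, so that $X$ is transcendental. If $M\ge2$ acts as the identity on the support of $m$, then $p$ satisfies \eqref{star}. Lemma \ref{easy}(3) gives a contracting correspondence with $f^*\omega_p^2=M^{-2}\pi^*\omega_p^2$ and $\deg f/\deg\pi=M^{-2}$. By Corollary \ref{line}, $q_X$ is a multiple of $\omega_p^2$. This proves \eqref{norm}, and the same argument applies to $Y$.

The curve $E\setminus\{0\}$ is transcendental, and $Q(E\setminus\{0\})=\CC\,dz^2$. By Fact \ref{KS} we can fix $\delta$ with $\nu(E)\ne0$. If $E$ and $E'$ are isogenous, then $\nu(E)=\nu(E')$ by Lemma \ref{trace}. If $X\Leftrightarrow Y$, the same equality follows from Theorem \ref{schwarz}. So it is enough to prove that
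\[
X\Rightarrow Y\ \text{ and }\ \|\kappa_X\|=\|\kappa_Y\|\ne0\quad\text{imply}\quad(E,m)\succeq(E',m').
\]

Let $(\pi,f)$ be a correspondence from $X$ to $Y$, with source $Z$. By Theorem \ref{schwarz} and \eqref{norm}, we have $\pi^*\omega_p=\lambda f^*\omega_{p'}$ for some $\lambda\in\CC^*$. The periods of $f^*\omega_{p'}$ on $\ov Z$ form a subgroup $\Lambda_1$ of finite index in $\Lambda'$, and $\lambda\Lambda_1\subset\Lambda$. Thus $\lambda\Lambda'$ and $\Lambda$ are commensurable.

The map $p'f$ lifts to a surjective map $r\colon\ov Z\to\CC/\Lambda_1$. Comparing differentials gives $p\pi=\lambda r+b$ modulo $\Lambda$, for some $b\in\CC$. Given $z\in\CC$, choose $w\in\ov Z$ with $r(w)=z$ modulo $\Lambda_1$. Lemma \ref{divide} shows that $m'(z)=\eps_{p'}(f(w))$ divides $\eps_p(\pi(w))=m(\lambda z+b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(E,m)$ be an orbicurve of a Latt\`es curve. By Lemma \ref{easy}, its models are equivalent to that curve, so they are transcendental. Hence $j(E)$ is transcendental, for otherwise $E$, its torsion points and the models could all be defined over $\Qbar$. It follows from Theorem \ref{compare}(2) that two Latt\`es curves are equivalent if and only if any chosen orbicurves satisfy the relation $\succeq$ in both directions.

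Commensurable curves are equivalent. If $X\Leftrightarrow Y$ and the curves are not commensurable, then $Y$ is also transcendental, and both are Latt\`es curves by Theorem \ref{char}.
\end{proof}

\begin{exmp}\label{En}
For $2\le n\le\infty$, let $(E,n)$ denote the orbicurve with support $\{0\}$ and $m(0)=n$. Let $j(E)$ be transcendental. Theorem \ref{compare} gives
\[
(E,n)\Rightarrow(E,n')\quad\text{if and only if}\quad n'\mid n.
\]
Also, $(E,n)\Leftrightarrow(E',n')$ if and only if $n=n'$ and $E,E'$ are isogenous. Suppose next that $m$ takes a value $n$ which is divisible by all its other values. Then $(E,m)\Leftrightarrow(E,n)$. In one direction use a translation, and in the other multiply by an integer that annihilates the support.
\end{exmp}

\section{Rigidity of postcritically finite correspondences}\label{pcf}

Let $\pi,f\colon C'\to C$ be maps of projective curves, and consider the multivalued map $F=\pi\circ f^{-1}$ on $C$. We call $F$ \emph{postcritically finite} if there is a finite set $P\subset C$ such that $P$ contains the critical values of $\pi$, $F(P)\subset P$, and $C\setminus P$ is hyperbolic. The last condition cannot be dropped, as one sees by taking $\pi$ to be the identity, $f$ any rational map and $P$ empty. When $f$ is the identity of $\PP^1$ and $\deg\pi\ge2$ we recover the usual notion, and the theorem below is then a consequence of Thurston's theorem \cite{DH}.

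Recall that an elliptic curve with Weierstrass function $\wp$ and an integer $N$ with $|N|\ge2$ define a \emph{flexible Latt\`es map} $L$, by $\wp\circ[N]=L\circ\wp$.

\begin{thm}\label{thurston}
If $F=\pi\circ f^{-1}$ is postcritically finite, then at least one of the following holds.
\begin{enumerate}
\item The curves $C,C'$ and the maps $\pi,f$ can be defined simultaneously over $\Qbar$.
\item There is a nonconstant $r\in\CC(C)$ with $r\circ\pi=r\circ f$.
\item There are a nonconstant $r\in\CC(C)$ and a flexible Latt\`es map $L$ with $r\circ\pi=L\circ r\circ f$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $X=C\setminus P$ and $Z=\pi^{-1}(X)$. Then $\pi\colon Z\to X$ is a cover, and $f(Z)\subset X$ because $F(P)\subset P$.

Suppose that $X$ can be defined over $\Qbar$. Then so can the cover $\pi$. By the theorem of de Franchis there are finitely many maps from $Z$ to the hyperbolic curve $X$. They are permuted by $\operatorname{Aut}(\CC/\Qbar)$, so each is defined over $\Qbar$. This gives (1).

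Now let $X=\Gamma\backslash\HH$ be transcendental. If $f\colon Z\to X$ is a cover, then the correspondence is induced by an element of the commensurator $\Gamma_0$ of $\Gamma$. By Fact \ref{margulis}, $\Gamma$ has finite index in $\Gamma_0$. Any nonconstant rational function on $\Gamma_0\backslash\HH$ then gives (2).

If $f$ is not a cover, apply Theorem \ref{quotient}. When $X'=X$, the function $r=\wp\circ p$ gives (3). Otherwise let $\sigma$ be the deck involution of $X'\to X$. Since $\sigma^*\omega=-\omega$, we have $p\circ\sigma=w-p$ for some $w\in E$. The nonempty set $\{\eps_p\ne1\}$ is stable under $\sigma$, and $p$ maps it to torsion points by Corollary \ref{islattes} and Lemma \ref{easy}(1). So $kw=0$ for some $k\ge1$. The function $r=\wp\circ[k]\circ p$ is invariant under $\sigma$, so it lies in $\CC(C)$. The relation in (3) holds on $Z'$, and hence on $C'$.
\end{proof}

\appendix
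\section{The special case of genus two}

Over $\Qbar$ the projective curves of genus two form a single equivalence class \cite{BT02,Univ}. For the remaining complex curves of genus two, our classification takes the following explicit form.

\begin{prop}
A transcendental projective curve $X$ of genus two is a Latt\`es curve if and only if one of the following holds.
\begin{enumerate}
\item $X$ has a map of degree two to an elliptic curve $E$, and the two branch points differ by a torsion point.
\item $X$ has a map of degree four to an elliptic curve $E$, with two double points in one fiber.
\item $X$ is given by $y^2=x(x-1)(x-t)(x-a)(x-b)$, where $a$ and $b$ are the $x$-coordinates of torsion points of $E\colon y^2=x(x-1)(x-t)$.
\item $X$ has a map of degree three to an elliptic curve $E$, with a triple point.
\end{enumerate}
In the first three cases $X\Leftrightarrow(E,2)$, and in the last $X\Leftrightarrow(E,3)$. Thus the equivalence classes of these curves correspond bijectively to the pairs consisting of a number $n\in\{2,3\}$ and an isogeny class of elliptic curves with transcendental $j$-invariant.
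\end{prop}

\begin{proof}
In cases (1), (2) and (4) there is no further ramification, by Riemann--Hurwitz. After a translation, $X$ is therefore a model of a torsion orbicurve. In case (3), the normalization $X'$ of $X\times_{\PP^1}E$ is an \'etale double cover of $X$. Its projection to $E$ has degree two and is branched at the four points above $a$ and $b$, so $X'$ is such a model. In each case $X$ is a Latt\`es curve by Theorem \ref{char}, and Example \ref{En} identifies its class. Case (1) occurs for every $E$. So does case (4), because a $3$-cycle is a commutator in $S_3$.

Conversely, let $X$ be a Latt\`es curve. By Theorem \ref{char} it has a contracting correspondence. Take $q$ and $p$ as in Theorem \ref{quotient}. By Corollary \ref{islattes} and Lemma \ref{easy}, the branch points of $p$ are torsion, and some fiber of $p$ consists entirely of ramified points.

Suppose that $q$ is a square on $X$. Then $p\colon X\to E$ has either one triple point or two double points. The fiber just mentioned consists of one double point, two double points or one triple point. These are cases (1), (2) and (4).

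Suppose that $q$ is not a square. Write $X$ as $y^2=s(x)$ with $\deg s=6$. Then $q=h(x)\,dx^2/y^2$ with $\deg h\le2$, and we regard $h$ as having two roots in $\PP^1$. They are distinct because $q$ is not a square. They are roots of $s$ because the zeros of $q$ have even order. So $q=dx^2/g(x)$, where $g=s/h$ is a quartic.

Let $E_1$ be the curve $v^2=g(x)$, with its origin above a root of $g$. Then $X'$ maps to $E_1$ with degree two, and up to sign $\omega$ is the pullback of $dx/v$. This map is ramified, so it is surjective on fundamental groups. Hence we may identify it with $p$, up to sign and translation. Its branch points are the points $\pm u_1,\pm u_2$ above the roots of $h$. Their differences are torsion, so $u_1$ and $u_2$ are torsion. Moving the roots of $g$ to $0,1,t,\infty$ gives case (3).
\end{proof}

\end{document}
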